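\documentclass[10pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\eproof{\hfill\rule{3mm}{3mm}\medskip}
\newcommand{\Hn}{{\bf H}^n}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Mirror area of hyperbolic $n$-orbifolds and the dimension of Coxeter polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the mirror boundary of a finite volume hyperbolic $n$-orbifold has area exponentially small in $n$ compared with the volume. The proof splits the overlaps between collars of mirrors into pieces indexed by corners, cusps and orthogeodesics, and measures each piece by an elementary integral. It follows that ${\bf H}^n$ contains no Coxeter polytope of finite volume when $n\geq 60$. The previous bound, due to Prokhorov and Khovanskii, was $n\geq 996$.
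\end{abstract}

\section{Introduction}

Let $\Lambda$ be a discrete group of isometries of $\Hn$ such that the orbifold $M=\Hn/\Lambda$ has finite volume. A {\em mirror} is the fixed hyperplane of a reflection in $\Lambda$, and the {\em boundary} $\partial M$ is the image in $M$ of the union of the mirrors. Hyperbolic manifolds with totally geodesic boundary are examples in which the mirrors are disjoint. At the other extreme are the finite volume {\em Coxeter polytopes}, the convex polytopes whose dihedral angles are integer submultiples of $\pi$. For these, $\Lambda$ is generated by the reflections in the facets. Decomposing the overlaps between collars of mirrors leads to the following estimate.

\begin{theorem}\label{vol}
If $n\geq 60$, then every finite volume hyperbolic $n$-orbifold $M$ satisfies
$$\Vol(M)\geq H_n\cdot\Area(\partial M),\qquad H_n=\frac{1.29\,\big((13/9)^{n/2}-1\big)}{n\,(1447n-9612)}.$$
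\end{theorem}

The starting point is the work of Bridgeman and Kahn \cite{BK} on manifolds with geodesic boundary. They reduce an integral over $M$ to a sum of model integrals, one for each pair of boundary planes, and they bound the volume by weighing such a term against a collar of the boundary. We follow this scheme for planes that may cross. If $\partial M$ is large, then on average a point lies in the collars of very many mirrors. The model integrals show that nearly all pairs of these mirrors are placed like two facets of a Coxeter polytope. Linear algebra then limits their number to $O(n)$.

On the other hand, a convex polytope of finite volume has boundary area at least $n-1$ times its volume. Comparing the two inequalities gives our main result.

\begin{theorem}\label{dim}
If $n\geq 60$, then there is no Coxeter polytope of finite volume in $\Hn$. More generally, if $\Lambda$ is a lattice in the isometry group of $\Hn$, $n\geq 60$, and $W$ is the subgroup generated by its reflections, then $\Lambda/W$ is not amenable.
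\end{theorem}

To our knowledge, the best earlier bound for finite volume Coxeter polytopes is $n\geq 996$, proved by Prokhorov and Khovanskii in 1986 \cite{Pro,Kho}. Lowering it has been a long-standing problem. We do not find the optimal dimension: the highest known example has $n=21$, and the range $22\leq n\leq 59$ is left open.

\section{Decomposition via pencils}

This section introduces three counting functions $N$, $g$ and $b$ on $M$. From here until the end of Section 6 we assume $n\geq 60$, and we write $V=\Vol(M)$ and $A=\Area(\partial M)$. Standard facts on cusps and reflection groups can be found in \cite{Rat,Vin85}.

We realize $\Hn$ as a sheet of the hyperboloid $\ip{x}{x}=-1$ in ${\bf R}^{n,1}$. A hyperplane $H$ that misses $x$ has a unique unit normal $\alpha$ with $\ip{\alpha}{x}>0$, which we call its {\em normal towards $x$}. It satisfies $\ip{\alpha}{x}=\sinh d(x,H)$. The mirrors form a locally finite $\Lambda$-invariant family. Their union has measure zero, and we ignore points that lie on it.

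Fix $r>0$ by
$$\sinh r=\frac23,\qquad\mbox{so that}\qquad \cosh^2r=\frac{13}{9}.$$
A mirror is {\em close} to $x$ if its distance from $x$ is at most $r$. The number $N(x)$ of mirrors close to $x$ is a function on $M$.

We will use the following unfolding identity twice. Suppose that $\Lambda$ permutes a countable set of indices $i$, with stabilizers $\Lambda_i$, and that the measurable functions $u_i\geq0$ satisfy $u_{\gamma i}=u_i\circ\gamma^{-1}$. Then
\begin{equation}\label{unfold}
\int_M\sum_i u_i=\sum_{i \bmod \Lambda}\ \int_{\Hn/\Lambda_i}u_i .
\end{equation}

\begin{lemma}\label{collar}
Let $S_n(r)=\int_0^r\cosh^{n-1}t\,dt$. Then
$$\int_M N=A\cdot S_n(r)\qquad\mbox{and}\qquad\int_M N^2<\infty.$$
\end{lemma}

\noindent{\bf Proof:} Apply (\ref{unfold}) to the indicator functions of the $r$-neighborhoods of the mirrors. The stabilizer $\Lambda_H$ of a mirror $H$ contains the reflection that exchanges its two sides. Hence the one-sided collar over a fundamental domain in $H$ is a fundamental domain for $\Lambda_H$ in the $r$-neighborhood of $H$. As in \cite{BK}, this collar has volume $\Area(H/\Lambda_H)\,S_n(r)$. The areas $\Area(H/\Lambda_H)$, taken over the orbits of mirrors, add up to $A$.

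The function $N$ is bounded on compact sets, so for the second claim we need only consider the finitely many cusps. In the upper half-space, with height $y$, represent a cusp by a horoball $B=\{y\geq1\}$ that is precisely invariant under its stabilizer. The stabilizer acts on the horosphere $\partial B$ as a crystallographic group. If $x$ has height $y>e^r$, then any mirror close to $x$ meets the interior of $B$, so its reflection belongs to the stabilizer. The mirrors of a crystallographic group form finitely many families of equally spaced parallel hyperplanes. Therefore $N(x)=O(y)$, and $\int_1^\infty y^2y^{-n}\,dy$ is finite.
\eproof

The normals of two distinct mirrors span a plane $\Pi\subset{\bf R}^{n,1}$. Their {\em pencil} is the set $p$ of all mirrors with normals in $\Pi$. Each pair of mirrors thus belongs to exactly one pencil. The {\em order} of $p$ is its cardinality $m\in\{2,3,\ldots,\infty\}$.

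A pencil is locally finite and is invariant under the reflections in its members. So its members are equally spaced, and it has one of three forms.
\begin{itemize}
\item A {\em corner}: $m<\infty$ hyperplanes through a subspace of codimension two, with consecutive ones at angle $\theta=\pi/m$.
\item A {\em cusp}: parallel vertical hyperplanes in the upper half-space, with Euclidean spacing $\theta$.
\item An {\em orthogeodesic}: hyperplanes perpendicular to a common geodesic, with consecutive ones at distance $\theta$.
\end{itemize}
The members of $p$ cut $\Hn$ into {\em sectors}. Two mirrors {\em flank} $x$ if they bound the sector of their pencil that contains $x$. In that case their normals towards $x$ have inner product $-\cos(\pi/m)$, $-1$ or $-\cosh\theta$, according to the form of the pencil. In particular, for a flanking pair,
\begin{equation}\label{gram}
\ip{\alpha}{\beta}=0\qquad\mbox{or}\qquad\ip{\alpha}{\beta}\leq-\tfrac12 .
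\end{equation}

Among the unordered pairs of mirrors that are both close to $x$, let
\begin{itemize}
\item $g(x)$ be the number that flank $x$ and are not orthogonal;
\item $b(x)$ be the number that do not flank $x$.
\end{itemize}
Pencils of order two contribute to neither function, and clearly $2g\leq N^2$. The aim of the next two sections is to show that $b$ is much smaller than $g$ on average.

\section{Integral formula}

Fix a pencil $p$ of order $m\geq3$. We introduce coordinates $(R,\tau,\zeta)$ on $\Hn$, away from a null set, together with a sign $\epsilon$ and a function $\sn$.

For a corner, let $\rho$ be the distance to the common subspace, $\tau$ the angle around it, and $\zeta\in{\bf H}^{n-2}$ the projection to it. The metric is $d\rho^2+\sinh^2\!\rho\,d\tau^2+\cosh^2\!\rho\,d\zeta^2$. We put $R=\sinh\rho$, $\epsilon=1$ and $\sn=\sin$.

For a cusp, use upper half-space coordinates $(\tau,\zeta,y)$ with $\zeta\in{\bf R}^{n-2}$, in which the mirrors are level sets of $\tau$. We put $R=1/y$, $\epsilon=0$ and $\sn\psi=\psi$.

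For an orthogeodesic, let $\rho$ be the distance to the common perpendicular, $\tau$ the position along it, and $\zeta\in{\bf S}^{n-2}$ the normal direction. The metric is $d\rho^2+\cosh^2\!\rho\,d\tau^2+\sinh^2\!\rho\,d\zeta^2$. We put $R=\cosh\rho$, $\epsilon=-1$ and $\sn=\sinh$.

The coordinate $R$ ranges over $(0,\infty)$ in the first two cases and over $(1,\infty)$ in the third. In all three cases, if $H\in p$ is given by $\tau=\tau_H$, then
\begin{equation}\label{coords}
\sinh d(x,H)=R\,|\sn(\tau-\tau_H)|,\qquad d\Vol=(R^2+\epsilon)^{\frac{n-3}{2}}R\,dR\,d\tau\,d\zeta .
\end{equation}
Set $\nu=(n-1)/2$ and
$$f(\psi)=\epsilon+\frac{4}{9\sn^2\psi}.$$
For each integer $k$ with $2\leq k\leq m$, define
\begin{equation}\label{Phi}
\Phi_k(p)=\int_{(k-1)\theta/2}^{k\theta/2}\Big(\max\{f(\psi),0\}^{\nu}-\max\{\epsilon,0\}\Big)\,d\psi .
\end{equation}

\begin{lemma}\label{formula}
There are weights $c_p\in[0,\infty]$ such that
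$$\int_M g=\sum_p c_p\,\Phi_2(p),\qquad \int_M b=\sum_p c_p\sum_{k=3}^{m}(k-1)\,\Phi_k(p).$$
The sums run over the $\Lambda$-orbits of pencils of order $m\geq3$, with the convention $\infty\cdot0=0$.
\end{lemma}

\noindent{\bf Proof:} For almost every $x$, the smallest difference in $\tau$ between $x$ and a member of $p$ is a number $\varphi\in(0,\theta/2)$. List the members of $p$ by increasing distance from $x$. Their differences in $\tau$ from $x$ are then
$$\psi_1=\varphi,\quad\psi_2=\theta-\varphi,\quad\psi_3=\theta+\varphi,\quad\psi_4=2\theta-\varphi,\quad\ldots$$
For a corner these differences are taken modulo $\pi$, and the list has $m$ terms, all in $(0,\pi/2)$. As $\varphi$ runs over $(0,\theta/2)$, the number $\psi_k$ runs over $((k-1)\theta/2,k\theta/2)$ with unit speed.

The first two mirrors in the list are the pair that flanks $x$. Let $E_k$ be the set of points close to at least $k$ members of $p$. The contribution of $p$ to $g$ is therefore $1_{E_2}$. Since $\binom{l}{2}=\sum_{k=2}^l(k-1)$, its contribution to $b$ is $\sum_{k=3}^m(k-1)1_{E_k}$. By (\ref{coords}),
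$$E_k=\Big\{R\leq\frac{2}{3\sn\psi_k}\Big\}.$$

It remains to find the volume of $E_k/\Lambda_p$. Bisect each sector, and let $Y$ be a disjoint union of copies of the $\zeta$-space, one for each half-sector. Up to a null set, $\Hn$ is the product of $Y$ with the region in which $(\varphi,R)$ varies, and by (\ref{coords}) its volume is a product measure.

The stabilizer $\Lambda_p$ preserves $\varphi$ and $R$. (For a cusp, it acts by Euclidean similarities that preserve the spacing $\theta$, and hence by Euclidean isometries.) It acts on the factor $Y$ by isometries, properly, and freely off a null set. So it has a fundamental domain that is the product of the $(\varphi,R)$-region with a fundamental domain $D\subset Y$.

Integrating (\ref{coords}) first in $R$ and then in $\varphi$ gives
$$\Vol(E_k/\Lambda_p)=c_p\,\Phi_k(p),\qquad c_p=\frac{\Vol(D)}{n-1}.$$
The lemma now follows from (\ref{unfold}).
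\eproof

\section{Estimates for a single pencil}

The weight $c_p$ depends on the group, but it does not depend on $k$. So it is enough to compare the model integrals (\ref{Phi}) with one another.

\begin{lemma}\label{pencil}
Let $\eta_n=24\,(43/75)^{\nu}$. Every pencil $p$ of order $m\geq3$ satisfies
$$\sum_{k=3}^m(k-1)\,\Phi_k(p)\leq\eta_n\,\Phi_2(p).$$
\end{lemma}

The proof occupies the three subsections below. Throughout it we write $\lambda=k-1\geq2$.

\subsection{Cusps and orthogeodesics}
Here $\epsilon\leq0$ and $\sn(\lambda\psi)\geq\lambda\sn\psi$, so $f(\lambda\psi)\leq\lambda^{-2}f(\psi)$. The interval of integration for $\Phi_k$ lies in $(\lambda\theta/2,\lambda\theta)$. Rescaling by $\lambda$ gives $\Phi_k\leq\lambda^{2-n}\Phi_2$. Finally,
$$\sum_{\lambda\geq2}\lambda^{3-n}\leq2^{4-n}=8\,(1/4)^{\nu}\leq\eta_n .$$

\subsection{Corners of order three}
We begin with a remark that applies to all corners. The function $f(\psi)=1+\frac49\csc^2\psi$ is decreasing on $(0,\pi/2]$ and exceeds $1$. Put
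$$X_k=\int_{(k-1)\theta/2}^{k\theta/2}f^{\nu}\,d\psi=\Phi_k+\frac\theta2 .$$
Then $\theta/2<X_k\leq X_2$, and hence $\Phi_k/\Phi_2\leq X_k/X_2$.

Now let $m=3$. We must show that $2X_3\leq\eta_nX_2$. We have
$$f(\pi/6)=\frac{75}{27},\qquad f(\pi/3)=\frac{43}{27},\qquad f(\pi/2)=\frac{39}{27}.$$
The function $\log f$ is convex, because $f$ is a sum of two log-convex functions. On $[\pi/3,\pi/2]$ it lies below its chord, whose slope is $-a_1$. On $[\pi/6,\pi/3]$ it lies above its tangent at $\pi/6$, whose slope is $-a_2$. Here
$$a_1=\frac6\pi\log\frac{43}{39}>0.186,\qquad a_2=\frac{32\sqrt3}{25}<2.22 .$$
Since $\nu a_2\pi/6>30$, we obtain
$$X_3\leq\frac{f(\pi/3)^{\nu}}{\nu a_1},\qquad X_2\geq\frac{f(\pi/6)^{\nu}}{\nu a_2}\,(1-e^{-30}).$$
As $2a_2/a_1<23.9$, this gives $2X_3/X_2\leq24\,(43/75)^{\nu}$.

\subsection{Corners of order at least four}
The function $\psi^2f(\psi)$ is increasing on $(0,\pi/2]$. Therefore
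$$X_2\geq f(\theta/2)^{\nu}\int_{\theta/2}^{\theta}\Big(\frac{\theta}{2\psi}\Big)^{n-1}d\psi\geq\frac{\theta}{2(n-1)}\,f(\theta/2)^{\nu}.$$
We also have $X_k\leq\frac\theta2f(\lambda\theta/2)^{\nu}$. So
$$\frac{X_k}{X_2}\leq(n-1)\,q_\lambda^{\nu},\qquad\mbox{where}\quad q_\lambda=\frac{f(\lambda\theta/2)}{f(\theta/2)} .$$

We bound $q_\lambda$ in two ways. First, with $u=\sin^2(\theta/2)\leq\sin^2(\pi/8)<0.1465$,
$$q_\lambda\leq q_2=\frac{u+\frac{1}{9(1-u)}}{u+\frac49}<0.47 .$$
Indeed, on $[0,0.1465]$ the numerator is smaller than the denominator and increases faster. So the quotient is increasing, and its value at $0.1465$ is less than $0.469$.

Second, $\lambda\theta/2\leq\pi/2$ gives $\sin(\lambda\theta/2)\geq\lambda\theta/\pi$. Hence
$$f(\lambda\theta/2)\leq\frac{13}{9}\,\frac{\pi^2}{\lambda^2\theta^2},\qquad f(\theta/2)\geq\frac{16}{9\theta^2},\qquad q_\lambda\leq\frac{13\pi^2}{16\lambda^2}<\frac{9}{\lambda^2}.$$

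Using the second bound for two of the factors in $q_\lambda^\nu$ and the first for the rest, we find
$$\sum_{k=3}^m(k-1)\frac{X_k}{X_2}\leq(n-1)(0.47)^{\nu-2}\sum_{\lambda\geq2}\frac{81}{\lambda^3}\leq75(n-1)(0.47)^{\nu}.$$
The ratio of the last expression to $(43/75)^{\nu}$ is less than $13$ at $n=60$, and it decreases as $n$ grows from there. This finishes the proof of Lemma \ref{pencil}.
\eproof

Combining Lemmas \ref{formula} and \ref{pencil} with $2g\leq N^2$ gives the estimate we need.

\begin{corollary}\label{rare}
$\displaystyle 2\int_Mb\leq\eta_n\int_MN^2$.
\end{corollary}

\section{Properties of admissible sets}

A finite set $\Delta$ of unit spacelike vectors in ${\bf R}^{n,1}$ is {\em admissible} if every two distinct elements satisfy (\ref{gram}). For a real number $j>0$, we call $\Delta$ {\em $j$-bounded} if $\ip{Z}{Z}\geq-1/j$ for every $Z$ in its convex hull. Let $I(n,j)$ be the supremum of the cardinalities of the $j$-bounded admissible sets.

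If $T$ is timelike, then $T^\perp$ is positive definite. So every vector $Z$ satisfies
\begin{equation}\label{time}
\ip{Z}{Z}\geq-\frac{\ip{Z}{T}^2}{|\ip{T}{T}|}.
\end{equation}
Taking $T=x$ shows that the normals towards $x$ of the mirrors close to $x$ form a $\frac94$-bounded set.

Bounding $I(n,j)$ is similar to bounding a spherical code in which only one positive inner product is allowed. For such codes, bounds linear in the dimension were found by Bukh \cite{Buk} and by Balla, Dr\"axler, Keevash and Sudakov \cite{BDKS}. We need small explicit constants, so we give a direct proof. The trace inequality and the projection used below are familiar from the theory of codes. The minimization over a simplex is the device of Motzkin and Straus \cite{MS}.

\begin{lemma}\label{adm}
The function $I$ has the following properties.
\begin{enumerate}
\item If $j>8$, then $\displaystyle I(n,j)\leq\frac{2j-7}{j-8}\,n$.
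\item If $j>2$, then $\displaystyle I(n,j)\leq\frac{j}{j-2}\,\big(I(n-1,j+1)+3\big)$.
\end{enumerate}
Both hold in every dimension $n\geq2$.
\end{lemma}

\noindent{\bf Proof:} Let $\Delta$ be a $j$-bounded admissible set with $L\geq1$ elements.

(1) Fix $\alpha\in\Delta$. For $\beta\neq\alpha$ put $c_\beta=-\ip{\alpha}{\beta}$, and let $\kappa=\sum_{\beta\neq\alpha}c_\beta^2$. Each $c_\beta$ is zero or at least $1/2$, so $\sum c_\beta\leq2\kappa$.

For $t\geq0$, consider $Z=t\alpha+\sum c_\beta\beta$. Its coefficients are nonnegative and their sum is at most $t+2\kappa$. Since distinct elements of $\Delta$ have nonpositive inner product,
$$-\frac{(t+2\kappa)^2}{j}\leq\ip{Z}{Z}\leq t^2-2t\kappa+\kappa .$$
The choice $t=(j-2)\kappa/(j+1)$ yields $(j-2)^2\kappa^2\leq(j+1)(j\kappa+4\kappa^2)$. Therefore $\kappa\leq(j+1)/(j-8)$.

It follows that the squares of the entries of the Gram matrix of $\Delta$ add up to at most $L(2j-7)/(j-8)$. This sum equals the sum of the squares of the eigenvalues. The matrix has at most $n$ positive eigenvalues, and their sum is at least the trace, which is $L$. By the Cauchy--Schwarz inequality, $L^2/n\leq L(2j-7)/(j-8)$.

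(2) Choose $Z=\sum z_\alpha\alpha$, with $z_\alpha\geq0$ and $\sum z_\alpha=1$, so that $\ip{Z}{Z}$ is as small as possible. Write $\ip{Z}{Z}=-\mu$, so that $\mu\leq1/j$. The first order conditions for a minimum say that
\begin{equation}\label{min}
\ip{\beta}{Z}\geq-\mu\quad\mbox{for all }\beta\in\Delta,\qquad\mbox{with equality if }z_\beta>0 .
\end{equation}

Write $\alpha\sim\beta$ if $\alpha$ and $\beta$ are distinct and not orthogonal, and let $\deg\alpha$ be the number of $\beta$ with $\alpha\sim\beta$. By admissibility,
$$-\mu\leq\ip{\beta}{Z}\leq z_\beta-\frac12\sum_{\alpha\sim\beta}z_\alpha .$$
Summing over $\beta$ gives $\sum_\alpha z_\alpha\deg\alpha\leq2+2\mu L$. Hence there is an $\alpha$ with $z_\alpha>0$ and $\deg\alpha\leq2+2L/j$. Let $\Delta'$ consist of the elements of $\Delta$ orthogonal to this $\alpha$. Then
$$L=1+\deg\alpha+|\Delta'|\leq3+\frac{2L}{j}+|\Delta'| .$$

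The set $\Delta'$ is admissible in $\alpha^\perp\cong{\bf R}^{n-1,1}$, so it suffices to show that it is $(j+1)$-bounded. This is clear if $\mu\leq0$, so suppose $\mu>0$. By (\ref{min}), the vector $T=Z+\mu\alpha$ satisfies
$$\ip{T}{\alpha}=0,\qquad\ip{T}{T}=-\mu(1+\mu).$$
For $\beta\in\Delta'$ we have $\ip{\beta}{T}=\ip{\beta}{Z}$, and this number lies in $[-\mu,0]$. Indeed, it is at least $-\mu$ by (\ref{min}), it equals $-\mu$ if $z_\beta>0$, and it is a sum of nonpositive terms if $z_\beta=0$. By (\ref{time}), every $Z'$ in the convex hull of $\Delta'$ therefore satisfies
$$\ip{Z'}{Z'}\geq-\frac{\mu^2}{\mu(1+\mu)}=-\frac{\mu}{1+\mu}\geq-\frac{1}{j+1}.$$
\eproof

\begin{corollary}\label{size}
Let $I_n=1447n-9612$. If every two members of a set of mirrors close to $x$ flank $x$, then the set has at most $I_n$ members.
\end{corollary}

\noindent{\bf Proof:} The normals towards $x$ form an admissible $\frac94$-bounded set, so we estimate $I(n,\frac94)$. With $w(j)=(j-1)(j-2)$, part (2) of Lemma \ref{adm} becomes
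$$w(j)\,I(n,j)\leq w(j+1)\,I(n-1,j+1)+3w(j+1).$$
Apply this nine times, starting from $j=9/4$, and then apply part (1) with $j=45/4$. We have
$$w(9/4)=\frac{5}{16},\qquad w(45/4)=\frac{1517}{16},\qquad I(n-9,45/4)\leq\frac{62}{13}(n-9).$$
The identity $3w(j)=jw(j)-(j-1)w(j-1)$ shows that the additive terms sum to
$$\frac{45}{4}\cdot\frac{1517}{16}-\frac94\cdot\frac{5}{16}=\frac{17055}{16}.$$
Therefore
$$I(n,9/4)\leq\frac{1517\cdot62}{65}(n-9)+3411\leq1447(n-9)+3411=I_n .$$
\eproof

\section{Volume bounds}

When the mirrors are disjoint, inequalities between volume and boundary area are well established. For $n\geq3$, Bridgeman and Kahn \cite{BK} derive from their orthospectrum identity a bound of the form $V\geq C_nA^{(n-2)/(n-1)}$. A packing argument gives a linear one.

\begin{theorem}[Miyamoto \cite{Miy}]
For each $n\geq3$ there is a constant $\rho_n>0$ such that every finite volume hyperbolic $n$-manifold with totally geodesic boundary satisfies $V\geq\rho_nA$.
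\end{theorem}

Neither result is used here, and we claim no improvement for manifolds. What matters for reflection groups is that Theorem \ref{vol} allows corners of every order.

The last ingredient is Tur\'an's theorem, in the following form \cite{AS}: a graph with $N\geq1$ vertices and $b$ edges has a set of at least $N^2/(N+2b)$ pairwise nonadjacent vertices. We recall the statement to be proved.

\medskip
\noindent{\bf Theorem \ref{vol}.} {\em If $n\geq 60$, then every finite volume hyperbolic $n$-orbifold $M$ satisfies
$$\Vol(M)\geq H_n\cdot\Area(\partial M),\qquad H_n=\frac{1.29\,\big((13/9)^{n/2}-1\big)}{n\,I_n}.$$}

\noindent{\bf Proof:} We may assume that $A>0$. Given $x$, form the graph whose vertices are the mirrors close to $x$, with an edge joining each pair that does not flank $x$. It has $N(x)$ vertices and $b(x)$ edges. By Corollary \ref{size}, a set of pairwise nonadjacent vertices has at most $I_n$ elements. So Tur\'an's theorem gives
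$$N^2\leq I_n\,(N+2b)$$
almost everywhere on $M$. Integrating and applying Corollary \ref{rare}, we get
$$\int_MN^2\leq I_n\int_MN+I_n\eta_n\int_MN^2 .$$

We have $I_{60}=77208$ and $\eta_{60}<1.8\cdot10^{-6}$, so $I_{60}\eta_{60}<0.14$. For $n\geq60$ we also have $I_{n+1}/I_n<1.02$ and $\eta_{n+1}/\eta_n<0.76$. Thus $I_n\eta_n<0.14$ for all $n\geq60$.

By Lemma \ref{collar} the integral of $N^2$ is finite, so the last term can be moved to the left side. With the Cauchy--Schwarz inequality this gives
$$\frac{0.86}{V}\Big(\int_MN\Big)^2\leq0.86\int_MN^2\leq I_n\int_MN .$$
By Lemma \ref{collar} again, $0.86\,A\,S_n(r)\leq I_nV$. Finally,
$$S_n(r)\geq\int_0^r\frac{\sinh t}{\sinh r}\cosh^{n-1}t\,dt=\frac{3}{2n}\big((13/9)^{n/2}-1\big),$$
and $0.86\cdot\frac32=1.29$.
\eproof

\section{Dimension bounds and examples}

The opposite inequality is a form of the classical linear isoperimetric inequality in $\Hn$. Raimbault \cite{Rai} has used the related fact that much of the volume of a hyperbolic polytope lies near its boundary, in studying reflection groups of a fixed dimension.

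\begin{lemma}\label{iso}
Let $\Lambda$ be a lattice in the isometry group of $\Hn$, $n\geq2$, and let $W$ be the subgroup generated by its reflections. If $\Lambda/W$ is amenable, then $A\geq(n-1)V$.
\end{lemma}

\noindent{\bf Proof:} Let $P$ be the closure of a component of the complement of the mirrors, and let $\Sigma$ be its stabilizer in $\Lambda$. The group $W$ permutes these components simply transitively. Hence $\Sigma\cong\Lambda/W$, $M=P/\Sigma$ and $\partial M=\partial P/\Sigma$.

For a point $\xi$ at infinity, the unit vector field $U_\xi$ pointing away from $\xi$ has divergence $n-1$. Being amenable, $\Sigma$ preserves a probability measure on the sphere at infinity. The average $U$ of the fields $U_\xi$ with respect to this measure is smooth and $\Sigma$-invariant, with $|U|\leq1$ and $\operatorname{div}U=n-1$.

Choose compactly supported functions $\chi_l:M\to[0,1]$ that are $(1/l)$-Lipschitz and increase to $1$. The divergence theorem for $\chi_lU$ on $P/\Sigma$ gives
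$$(n-1)\int_M\chi_l\leq\int_{\partial M}\chi_l+\int_M|\nabla\chi_l|\leq A+\frac Vl .$$
Now let $l\to\infty$.
\eproof

\noindent{\bf Proof of Theorem \ref{dim}:} Suppose that $n\geq60$ and that $\Lambda/W$ is amenable. Theorem \ref{vol} and Lemma \ref{iso} give $V\geq H_nA\geq(n-1)H_nV$, so $(n-1)H_n\leq1$. However, $(13/9)^{30}>61805$, and therefore
$$59\,H_{60}>\frac{59\cdot1.29\cdot61804}{60\cdot77208}>1.01 .$$
When $n\geq60$ is increased by one, the factor $(n-1)/n$ increases, $(13/9)^{n/2}-1$ is multiplied by more than $1.2$, and $I_n$ is multiplied by less than $1.02$. So $(n-1)H_n>1$ for every $n\geq60$, which is a contradiction.

The reflections in the facets of a finite volume Coxeter polytope generate a lattice with $\Lambda=W$. So no such polytope exists when $n\geq60$.
\eproof

\noindent{\bf Coxeter polytopes.} The earlier general bounds are as follows.

\begin{theorem}[Vinberg \cite{Vin84}; Prokhorov \cite{Pro}, Khovanskii \cite{Kho}]
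There is no compact Coxeter polytope in $\Hn$ for $n\geq30$, and none of finite volume for $n\geq996$.
\end{theorem}

Their proofs are combinatorial. They rest on Nikulin's estimate \cite{Nik} for the average number of faces of a face of a simple polytope, which Khovanskii extended to polytopes that are simple at the edges. Theorem \ref{dim} replaces $996$ by $60$. It does not improve the bound for compact polytopes. Nor does it improve the bounds known for special classes, such as $n\geq30$ for arithmetic groups (see \cite{Bel}) and $n\geq13$ for right-angled polytopes \cite{Duf}. In the other direction, finite volume examples are known for $n\leq19$ (see \cite{Vin85}) and for $n=21$ \cite{Bor}.

\medskip
\noindent{\bf Conway's group.} Let $\Lambda$ be the group of isometries of ${\bf H}^{25}$ that preserve the even unimodular lattice $II_{25,1}$. Conway \cite{Con} showed that $\Lambda/W$ is the group of affine automorphisms of the Leech lattice, which is virtually abelian. Therefore the second assertion of Theorem \ref{dim} is false for $n=25$. The least dimension from which that assertion always holds lies between $26$ and $60$.

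\end{document}
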